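\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage[margin=1.15in]{geometry}
\usepackage[hidelinks]{hyperref}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\DeclarePairedDelimiter\ceil\lceil\rceil
\DeclarePairedDelimiter\floor\lfloor\rfloor
\DeclareMathOperator{\bx}{box}
\renewcommand{\ge}{\geqslant}
\renewcommand{\le}{\leqslant}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}

\begin{document}

\title{Sharp Asymptotics for Poset Dimension and Degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The \emph{dimension} of a poset $P$ is the size of a smallest family of linear extensions with intersection $P$. We show that the largest dimension of a poset whose comparability graph has maximum degree $\Delta$ is
\[
\tfrac{12}{\pi^2}\,\Delta\log\Delta+O(\Delta\log\log\Delta).
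\]
This improves both the lower bound of Erd\H{o}s, Kierstead and Trotter and the recent upper bound of Groenland, Montgomery, Nenadov and Sauermann, which together give the order of magnitude. We also show that the largest boxicity of a bipartite graph with maximum degree $\Delta$ is $(\frac{6}{\pi^2}+o(1))\Delta\log\Delta$, and that for arbitrary graphs it is asymptotically at most twice this.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Poset Dimension and Degree}

All posets and graphs in this paper are finite, and logarithms are natural. The \emph{dimension} $\dim(P)$ of a poset $P$ is the size of a smallest non-empty family of linear extensions with intersection $P$. Write $\dim(\Delta)$ for the largest dimension of a poset in which each element is comparable with at most $\Delta$ others.

F\"uredi and Kahn~\cite{FK86} showed that $\dim(\Delta)=O(\Delta\log^2\Delta)$, and Erd\H{o}s, Kierstead and Trotter~\cite{EKT91} used random posets of height two to show that $\dim(\Delta)=\Omega(\Delta\log\Delta)$. Scott and Wood~\cite{SW20} reduced the upper bound to $\Delta(\log\Delta)e^{O(\sqrt{\log\log\Delta})}$. The order of magnitude was settled in 2026 by Groenland, Montgomery, Nenadov and Sauermann~\cite{GMNS26}, who proved that
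\[
\dim(\Delta)\le 50\,\Delta\log\Delta\qquad\text{for }\Delta\ge5.
\]
Their argument gives the constant $20+o(1)$ as $\Delta\to\infty$.

Our main result is an asymptotic formula:
\begin{equation}\label{main}
\dim(\Delta)=\frac{12}{\pi^2}\,\Delta\log\Delta+O(\Delta\log\log\Delta).
\end{equation}
Here $12/\pi^2=1.2158\ldots$. The upper and lower bounds are Theorems~\ref{upper} and~\ref{lower}, which have more explicit error terms.

\subsection{Boxicity and Degree}

The \emph{boxicity} $\bx(G)$ of a graph $G$ is the least positive integer $d$ for which the vertices can be represented by axis-parallel boxes in $\mathbb{R}^d$, with two boxes meeting exactly when their vertices are adjacent. Write $\bx(\Delta)$ for the largest boxicity of a graph of maximum degree at most $\Delta$, and $\bx_{\mathrm{bip}}(\Delta)$ for the same maximum over bipartite graphs. Adiga, Bhowmick and Chandran~\cite{ABC11} showed that $\bx(\Delta)=\Theta(\dim(\Delta))$, so the earlier bounds above carry over to boxicity up to constant factors. We prove that
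\begin{equation}\label{bip}
\bx_{\mathrm{bip}}(\Delta)=\frac{6}{\pi^2}\,\Delta\log\Delta+O(\Delta\log\log\Delta).
\end{equation}
For arbitrary graphs we determine the constant only to within a factor of two:
\begin{equation}\label{gen}
\Big(\frac{6}{\pi^2}-o(1)\Big)\Delta\log\Delta\le\bx(\Delta)\le\Big(\frac{12}{\pi^2}+o(1)\Big)\Delta\log\Delta.
\end{equation}

\subsection{Unequal Degrees and Degeneracy}

For $k\le\Delta$, let $\dim(k,\Delta)$ be the largest dimension of a poset in which each element is greater than at most $k$ elements and less than at most $\Delta$ elements. The same proofs show that, as $\Delta\to\infty$,
\begin{equation}\label{unequal}
\dim(k,\Delta)=\Big(\frac{12}{\pi^2}+o(1)\Big)k\log\Delta
\qquad\text{whenever } k/\log\Delta\to\infty.
\end{equation}
Scott and Wood~\cite{SW20} asked how large the boxicity of a $k$-degenerate graph of maximum degree $\Delta$ can be. Majumder and Mathew~\cite{MM26} recently proved the upper bound $O(k\log\Delta)$. Our lower bound shows that this is the correct order of magnitude for $16\log\Delta\le k\le\Delta$ (see Corollary~\ref{degenerate}).

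\subsection{Related Work}

Our upper bound builds on the main idea of Groenland, Montgomery, Nenadov and Sauermann~\cite{GMNS26}: find orderings of a set of labels that work for \emph{almost all} small sets of labels, and then label the poset using the Lov\'asz Local Lemma. Elements with the same label are listed both forwards and backwards, as in~\cite{SW20,GMNS26}, and we begin with a partition in the manner of F\"uredi and Kahn~\cite{FK86}. To reach the sharp constant we choose the forward and backward orderings independently of each other, and we replace uniformly random orderings by ones in which the positions of each label are evenly spread. The second change leads to the Euler product $\prod_{i\ge1}(1-z^i)$, and hence to $\pi^2/6$. This product was used earlier, together with Latin rectangles, by Bir\'o, Hamburger, Kierstead, P\'or, Trotter and Wang~\cite{BHKPTW20} to bound the dimension of dense random posets.

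For the lower bound we follow~\cite{EKT91} in taking a random poset of height two and applying a union bound over the two ends of each linear extension. The main new point is that our poset is so large, compared with $\Delta$, that many elements must occupy almost the same positions in all these ends. Distinguishing such elements costs a factor of two. Thus the doubling caused by listing elements forwards and backwards is unavoidable.

\section{Tools}

Write $[n]:=\{1,\dots,n\}$. We use one direction of the connection between dimension and boxicity; a short proof appears in~\cite{SW20}.

\begin{lem}[\cite{ABC11}]\label{dimbox}
If $G$ is the comparability graph of a poset $P$, then $\dim(P)\le2\bx(G)$.
\end{lem}

We also need the Lov\'asz Local Lemma, a Chernoff bound, and Harris's inequality. A \emph{$p$-random} subset of a set contains each element independently with probability $p$.

\begin{lem}[\cite{EL75}]\label{LLL}
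Suppose that each event in a finite family has probability at most $p$, and is mutually independent of all but at most $D\ge1$ of the others. If $4pD\le1$, then some outcome avoids all the events.
\end{lem}

\begin{lem}[{see \cite[Theorem~2.1]{JLR00}}]\label{chernoff}
If $0<u<x$ and $X$ is a binomial random variable with mean at most $x-u$, then $\mathbb{P}(X\ge x)\le e^{-u^2/(2x)}$.
\end{lem}

\begin{lem}[\cite{Harris60}]\label{harris}
A $p$-random subset of $V$ meets all of the sets $F_1,\dots,F_r\subseteq V$ with probability at least $\prod_i\big(1-(1-p)^{|F_i|}\big)\ge\prod_i\big(1-e^{-p|F_i|}\big)$.
\end{lem}

The constant in both of our bounds comes from the function
\[
\varphi(x):=-\log(1-e^{-x})\qquad(x>0).
\]

\begin{lem}\label{phi}
For all real $\theta>0$ and $q\ge1$,
\[
\sum_{i\ge1}\varphi(\theta i)\le\frac{\pi^2}{6\theta}
\qquad\text{and}\qquad
\sum_{i=1}^{\ceil{q^2}}\varphi(i/q)\ge\frac{\pi^2q}{6}-\log q-3.
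\]
\end{lem}

\begin{proof}
The function $\varphi(x)=\sum_{j\ge1}e^{-jx}/j$ is positive and decreasing, and $\int_0^\infty\varphi=\sum_{j\ge1}j^{-2}=\pi^2/6$. This gives the first inequality. We have $\varphi(x)\le\log(2/x)$ for $x\le1$, and $\varphi(x)\le2e^{-x}$ for $x\ge1$. So the second sum is at least
\[
q\int_{1/q}^{q}\varphi\ \ge\ \frac{\pi^2q}{6}-(\log(2q)+1)-2qe^{-q}\ \ge\ \frac{\pi^2q}{6}-\log q-3.\qedhere
\]
\end{proof}

All our upper bounds reduce to one problem about hypergraphs. An ordering of the vertices of a hypergraph $H$ \emph{separates} a vertex $v$ from an edge $E$ if $v$ comes before all of $E$ or after all of $E$. Let $\sigma(H)$ be the size of a smallest non-empty family of orderings such that, for each edge $E$ and vertex $v\notin E$, some ordering in the family separates $v$ from $E$. The following reductions are standard; the first is due to F\"uredi and Kahn~\cite{FK86}.

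\begin{lem}\label{reduction}\leavevmode
\begin{enumerate}
\item[(a)] If $P$ is a poset and $H$ is the hypergraph on $P$ with edges $\{z:z\le_P y\}$ for $y\in P$, then $\dim(P)\le2\sigma(H)$.
\item[(b)] If $G$ is a graph and $H$ is the hypergraph of its closed neighbourhoods $N[v]$, then $\bx(G)\le2\sigma(H)$.
\item[(c)] If $G$ has bipartition $\{A,B\}$ and $H$ is the hypergraph on $A$ with edges $N(b)$ for $b\in B$, then $\bx(G)\le\sigma(H)+1$.
\end{enumerate}
\end{lem}

\begin{proof}
Take $\sigma(H)$ orderings as in the definition, and write $\tau(v)\ge1$ for the position of $v$ in an ordering $\tau$. For (a) and (b), add the reverse of each ordering. Whenever $v\notin E$, one of the resulting orderings puts $v$ after all of $E$.

(a) For each $\tau$, let $f(y):=\max\{\tau(z):z\le_P y\}$. Sorting $P$ by $f$, with ties broken by a fixed linear extension, gives a linear extension. If $x\not\le_P y$, then $f(x)\ge\tau(x)>f(y)$ for some $\tau$. Hence these linear extensions have intersection $P$.

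(b) For each $\tau$, give $v$ the interval $[\tau(v),\max\tau(N[v])]$. The intervals of adjacent vertices $u,v$ both contain $\max\{\tau(u),\tau(v)\}$. If $u\notin N[v]$, then their intervals are disjoint for any $\tau$ that puts $u$ after all of $N[v]$.

(c) For each $\tau$, represent $a\in A$ by the point $\tau(a)$, and $b\in B$ by the smallest interval containing $\tau(N(b))$, or by the point $0$ if $b$ is isolated. Adjacent vertices always meet, and every non-adjacent pair with a vertex in $A$ is disjoint for some $\tau$. In one more coordinate, represent $B$ by distinct points and each vertex of $A$ by an interval containing them all.
\end{proof}

\section{The Upper Bound}

A \emph{$(k,D)$-hypergraph} is a hypergraph in which each edge has at most $k$ vertices and each vertex lies in at most $D$ edges. We start by splitting the vertices into parts that meet each edge in few vertices.

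\begin{lem}\label{partition}
Let $1\le k\le D$ and $D\ge4$. Let $0<\varepsilon\le\frac12$ and $K:=\ceil{8\varepsilon^{-2}\log D}$. The vertex set of every $(k,D)$-hypergraph has a partition into $J:=\ceil{k/((1-\varepsilon)K)}$ possibly empty parts, each of which contains at most $K$ vertices of any edge.
\end{lem}

\begin{proof}
Put the vertices into parts independently and uniformly at random. By Lemma~\ref{chernoff}, a given edge has more than $K$ vertices in some part with probability at most $Je^{-\varepsilon^2K/2}\le D^{-3}$, since $J\le D$. This event is mutually independent of the corresponding events for all but at most $D^2$ edges. Apply Lemma~\ref{LLL}.
\end{proof}

The next lemma deals with $Q$ parts at once. The parts are shifted cyclically, so that every vertex is equally often near an end of an ordering.

\begin{lem}\label{batch}
Let $q\ge1$ be real, let $Q:=\ceil{q^2}$, and let $K,D,R$ be positive integers with
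\begin{equation}\label{condition}
R\Big(\frac{\pi^2q}{6}-\log q-3\Big)\ge\log(16Q^2K^2D).
\end{equation}
Let $H$ be a hypergraph in which each vertex lies in at most $D$ edges. Let $V_1,\dots,V_Q$ be disjoint sets of vertices, each containing at most $K$ vertices of any edge. Then there are at most $RQ(qK+3)$ orderings of $V(H)$ such that, for each edge $E$ and each $v\in(V_1\cup\dots\cup V_Q)\setminus E$, one of them separates $v$ from $E$.
\end{lem}

\begin{proof}
Let $\beta:=1/(16Q^2K^2D)$ and $m:=K/\beta$. Choose an even integer $g$ with $qK+1\le g\le qK+3$. Then
\[
(1-1/g)^K\ge e^{-K/(g-1)}\ge e^{-1/q}.
\]
A \emph{label} is an element of $[Q]\times[m]$, and its first coordinate is its \emph{class}. A \emph{round} is an element of $[Q]\times[R]\times\{+,-\}$, and its last coordinate is its \emph{sign}. In a round with first coordinate $\rho$, the \emph{rank} of a label of class $c$ is the element of $[Q]$ congruent to $c+\rho$ modulo $Q$. Thus each label takes each rank in exactly $R$ rounds of each sign.

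\smallskip\noindent\emph{Putting labels into bins.}
In each round, put each label into one of $g$ bins, making all these choices independently and uniformly at random. A label $x$ \emph{beats} a set $S$ of labels in a round if every label of $S\setminus\{x\}$ in the same bin as $x$ has larger rank than $x$. Call $S$ \emph{good} if
\begin{itemize}
\item every label beats $S$ in some round, and
\item every label in $S$ beats $S$ in at least one round of each sign.
\end{itemize}
Every subset of a good set is good.

Fix a label $x$ and a set $S$ with at most $K$ labels of each class. In a round where $x$ has rank $i$, at most $iK$ labels of $S\setminus\{x\}$ have rank at most $i$. So $x$ beats $S$ in that round with probability at least $(1-1/g)^{iK}\ge e^{-i/q}$. By Lemma~\ref{phi} and \eqref{condition}, the probability that $x$ beats $S$ in no round of a given sign is at most
\[
\prod_{i=1}^Q(1-e^{-i/q})^R=\exp\Big(-R\sum_{i=1}^Q\varphi(i/q)\Big)\le\beta.
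\]
The two signs are independent, so $S$ fails to be good with probability at most
\[
Qm\beta^2+2QK\beta=3QK\beta.
\]
Let $S^*$ be the random set obtained by drawing $K$ labels from each class, independently and uniformly. By averaging, we can fix the bins in all rounds so that $S^*$ fails to be good with probability at most $3QK\beta$.

\smallskip\noindent\emph{Labelling the vertices.}
Let $W:=V_1\cup\dots\cup V_Q$. Independently give each vertex of each $V_c$ a uniformly random label of class $c$. An edge $E$ is \emph{bad} if two vertices of $E\cap W$ have the same label, or if the set $S_E$ of labels on $E\cap W$ is not good. The first possibility has probability at most $QK^2/m=QK\beta$. By drawing further labels we can extend $S_E$ to a set distributed as $S^*$, so the second has probability at most $3QK\beta$. The event that $E$ is bad is mutually independent of the corresponding events for all but at most $QKD$ edges. Since $4\cdot4QK\beta\cdot QKD=1$, Lemma~\ref{LLL} gives a labelling with no bad edge.

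\smallskip\noindent\emph{Forming the orderings.}
Fix a linear order $\prec$ on $W$. For each round and each bin, list the vertices whose labels lie in that bin by increasing rank. Break ties by $\prec$ if the sign is $+$, and by the reverse of $\prec$ if the sign is $-$. Split the $g$ disjoint lists of each round into pairs. For each pair, form an ordering of $V(H)$ consisting of the first list, then the vertices in neither list, and then the reverse of the second list. This gives $2RQ\cdot g/2\le RQ(qK+3)$ orderings.

Let $E$ be an edge, and let $v\in W\setminus E$ have label $x$. If $x\notin S_E$, choose any round in which $x$ beats $S_E$. If $x\in S_E$, then exactly one vertex $u\in E\cap W$ has label $x$. In this case choose a round in which $x$ beats $S_E$ and whose sign puts $v$ before $u$. In either case, no vertex of $E$ precedes $v$ in its list for the chosen round. The ordering formed from that list separates $v$ from $E$.
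\end{proof}

\begin{cor}\label{hypergraph}
Let $H$ be a $(k,D)$-hypergraph with $1\le k\le D$, and let $D\to\infty$. Then
\begin{enumerate}
\item[(a)] $\sigma(H)\le\frac{6}{\pi^2}D(\log D+12\log\log D+O(1))$;
\item[(b)] if $k/\log D\to\infty$, then $\sigma(H)\le(\frac{6}{\pi^2}+o(1))k\log D$.
\end{enumerate}
\end{cor}

\begin{proof}
Take the partition from Lemma~\ref{partition}. After adding empty parts, arrange the parts into $\ceil{k/((1-\varepsilon)KQ)}$ groups of $Q$, and apply Lemma~\ref{batch} to each group. Whenever \eqref{condition} holds, this gives
\begin{equation}\label{count}
\sigma(H)\le\Big(\frac{k}{1-\varepsilon}+QK\Big)R\Big(q+\frac3K\Big).
\end{equation}
It remains to choose the parameters. Let $L:=\log D$.

For (a), take $\varepsilon:=1/L$, $R:=1$ and $q:=\frac{6}{\pi^2}(L+12\log L)$. Then $K=\Theta(L^3)$ and $Q=\Theta(L^2)$. The left side of \eqref{condition} is $L+11\log L+O(1)$ and the right side is $L+10\log L+O(1)$. So \eqref{condition} holds for large $D$, and \eqref{count} gives $\sigma(H)\le Dq+O(D)$.

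For (b), fix $\varepsilon\in(0,\frac12]$, and fix $q\ge1$ with $\log q+3\le\varepsilon\pi^2q/6$. Take
\[
R:=\ceil*{\frac{6(1+\varepsilon)L}{(1-\varepsilon)\pi^2q}}.
\]
Now $K=\Theta(L)$ and $Q$ is constant. The left side of \eqref{condition} is at least $(1+\varepsilon)L$ and the right side is $(1+o(1))L$. Since $QK=o(k)$, inequality \eqref{count} gives
\[
\sigma(H)\le(1+o(1))\frac{1+\varepsilon}{(1-\varepsilon)^2}\cdot\frac{6}{\pi^2}kL.
\]
As $\varepsilon$ was arbitrary, (b) follows.
\end{proof}

We can now read off the upper bounds announced in the introduction.

\begin{thm}\label{upper}
As $\Delta\to\infty$, each of $\dim(\Delta)$, $\bx(\Delta)$ and $2\bx_{\mathrm{bip}}(\Delta)$ is at most
\[
\frac{12}{\pi^2}\,\Delta\big(\log\Delta+12\log\log\Delta+O(1)\big).
\]
If $k\le\Delta$ and $k/\log\Delta\to\infty$, then $\dim(k,\Delta)\le(\frac{12}{\pi^2}+o(1))k\log\Delta$.
\end{thm}

\begin{proof}
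For the first statement, the hypergraphs in Lemma~\ref{reduction} are $(\Delta+1,\Delta+1)$-hypergraphs. For the second, the hypergraph in Lemma~\ref{reduction}(a) is a $(k+1,\Delta+1)$-hypergraph. Apply Corollary~\ref{hypergraph}.
\end{proof}

\section{The Lower Bound}

Throughout this section $\Delta$ exceeds a sufficiently large absolute constant, and
\begin{gather*}
\ell:=\log\Delta,\qquad \lambda:=\ell-27\log\ell,\qquad p:=e^{-\ell^6},\\
h:=\ceil{3\ell/p},\qquad w:=\ceil{1/(p\ell^3)},\qquad s:=\ceil{p^{-2/3}}.
\end{gather*}
Note that $h\le4\ell/p$ and $w\le2/(p\ell^3)$.

From now on, a \emph{list} in a set $V$ is a sequence of at most $h$ distinct elements of $V$. Given a family $\cL$ of lists, a set $N$ \emph{blocks} an element $v$ if, in every list of $\cL$ that contains $v$, some element of $N$ comes strictly before $v$. It \emph{blocks} a set $X$ if it blocks every element of $X$. Families of lists or sets may have repeated members.

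The lists will be the ends of linear extensions, and $N$ will be a neighbourhood in a random graph. The first lemma finds many sets that are easy to block.

\begin{lem}\label{twins}
Let $V$ be a set of size $n$, where $d:=pn$ satisfies $1\le d\le\Delta$. Let $\cL$ be a family of at most $\frac{12}{\pi^2}d\lambda$ lists in $V$, and let $M:=\ceil{n/(8\ell s)}$. Then there are pairwise disjoint $s$-element sets $X_1,X_1',\dots,X_M,X_M'\subseteq V$ and families $\cF_1,\dots,\cF_M$ of subsets of $V$ with the following properties, where $U_i:=\bigcup\cF_i$.
\begin{enumerate}
\item[(i)] Every set that meets $X_i'$ and all members of $\cF_i$ blocks $X_i$.
\item[(ii)] Each $F\in\cF_i$ has $|F|\ge w$, and $\sum_{F\in\cF_i}\varphi\big((1-1/\ell)^2p|F|\big)\le\lambda+4$.
\item[(iii)] $|U_i|\le\ell^4h$, and each element of $V$ lies in $U_i$ for at most $\ell^4h/s$ indices $i$.
\end{enumerate}
\end{lem}

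\begin{proof}
Let $t:=|\cL|$, so $t\le2d\ell$. An element is \emph{frequent} if it lies in more than $\ell^4$ lists. There are at most $th/\ell^4\le8n/\ell^2$ frequent elements. Delete them from all the lists. A set that blocks a non-frequent element for the shortened lists also blocks it for the original lists, so we work with the shortened lists from now on.

Cut each list into consecutive \emph{cells} of $w$ elements, the last of which may be smaller, and number the cells of each list $0,1,2,\dots$. At most $tw\le4n/\ell^2$ elements lie in a cell numbered $0$. Let $\theta:=(1-1/\ell)^2pw$, and give a cell numbered $c\ge1$ the \emph{weight} $\varphi(\theta c)$. The weight of an element is the total weight of the cells with positive number that contain it. By Lemma~\ref{phi}, the weights of all elements sum to at most
\[
tw\cdot\frac{\pi^2}{6\theta}\le\frac{2\lambda n}{(1-1/\ell)^2}.
\]
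Hence at least $n/\ell$ elements have weight at most $2\lambda(1-1/\ell)^{-3}\le2(\lambda+4)$. Call an element \emph{useful} if it has weight at most $2(\lambda+4)$, is not frequent, and lies in no cell numbered $0$. There are at least $n/\ell-12n/\ell^2\ge n/(2\ell)$ useful elements.

The \emph{type} of a useful element is the set of cells containing it. There are at most $t\ceil{h/w}<\Delta^2$ cells, and a type consists of at most $z:=\floor{\ell^4}$ of them. So there are at most $\Delta^{2z}\le e^{2\ell^5}$ types.

We choose the pairs $X_i,X_i'$ in turn. When we come to the $i$-th pair, at most $2s(M-1)<n/(4\ell)$ elements have been used, so at least $n/(4\ell)$ useful elements remain. Since $n/s\ge\frac12e^{\ell^6/3}$, we have $n/(4\ell)\ge e^{2\ell^5}2^{z+1}s$. Thus there are disjoint sets $X,X'$, each consisting of $2^zs$ unused useful elements, such that all elements of $X\cup X'$ have the same type.

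Consider in turn the at most $z$ lists containing $X\cup X'$. Suppose that currently $|X|=|X'|=2u$. If the $u$-th element of $X$ in the current list precedes the $u$-th element of $X'$, keep only the first $u$ elements of $X$ and the last $u$ elements of $X'$. Otherwise do the same with $X$ and $X'$ interchanged. At the end, shrink both sets to size $s$. Now in each of these lists, one of the two sets lies entirely before the other.

This divides the cells of the common type into two groups, according to which set comes first. One group has total weight at most $\lambda+4$. Name the two sets $X_i$ and $X_i'$ so that $X_i$ comes first in the cells of this group. For each cell in this group, put into $\cF_i$ the union of the earlier cells of its list. A cell numbered $c$ contributes a set of size $cw$, and $c\ge1$, so (ii) holds. In every list that meets $X_i$, all of $X_i$ is preceded either by $X_i'$ or by a member of $\cF_i$. This gives (i).

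Finally, $U_i$ is contained in the union of the at most $\ell^4$ lists that contain $X_i$. Each element lies in at most $\ell^4$ lists, and each list contains at most $h/s$ of the sets $X_i$. This gives (iii).
\end{proof}

We next show that a random set has many nearly independent chances to block one of the sets $X_i$.

\begin{lem}\label{blocking}
In the setting of Lemma~\ref{twins}, let $I\subseteq[M]$ with $|I|\ge M/4$. The probability that a $p$-random subset of $V$ blocks none of the sets $X_i$ with $i\in I$ is at most $\exp(-d\ell^{10}/\Delta)$.
\end{lem}

\begin{proof}
Let $r:=\ceil{d/\ell^{16}}$. Take independent random subsets $N_0,N_1,\dots,N_r$ of $V$, where $N_0$ is $(1-1/\ell)p$-random and the others are $p/(\ell r)$-random. Their union $N$ is $p'$-random for some $p'\le p$. Blocking is preserved by taking supersets, so it suffices to prove the bound for $N$.

We perform $r$ steps, each of which selects at most one index. At the start of step $j$, let $U$ be the union of the sets $U_i$ over the indices selected so far. At this point only $N_1,\dots,N_{j-1}$ and $N_0\cap U$ will have been revealed. Call an index $i$ \emph{fresh} if $|U_i\cap U|\le w/\ell$. By (iii),
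\[
\sum_{i=1}^M|U_i\cap U|\le|U|\cdot\frac{\ell^4h}{s}\le\frac{(r-1)\ell^8h^2}{s}\le\frac{dh^2}{\ell^8s}.
\]
So the number of indices that are not fresh is at most
\[
\frac{dh^2}{\ell^7sw}\le\frac{16n}{\ell^2s}\le\frac M8.
\]
Hence the sets $X_i'$ with $i\in I$ fresh have total size at least $Ms/8\ge n/(64\ell)$. Reveal $N_j$. It meets one of these sets with conditional probability at least
\[
\alpha:=1-\exp\Big(-\frac{d}{64\ell^2r}\Big).
\]
If it does, select the least fresh $i\in I$ with $N_j\cap X_i'\ne\emptyset$, and reveal $N_0\cap(U_i\setminus U)$. The step \emph{succeeds} if an index $i$ is selected and $N_0$ meets $F\setminus U$ for every $F\in\cF_i$. In that case $N$ blocks $X_i$, by (i).

As $i$ is fresh, each $F\in\cF_i$ satisfies $|F\setminus U|\ge|F|-w/\ell\ge(1-1/\ell)|F|$. Nothing about $N_0\setminus U$ had been revealed when $i$ was selected. By Lemma~\ref{harris} and (ii), once $i$ is selected the step succeeds with conditional probability at least
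\[
\prod_{F\in\cF_i}\Big(1-e^{-(1-1/\ell)^2p|F|}\Big)\ge e^{-\lambda-4}=\frac{\ell^{27}}{e^4\Delta}.
\]
So each step succeeds with probability at least $\alpha e^{-\lambda-4}$, whatever happened before. Since $1-e^{-x}\ge\frac12\min\{1,x\}$ for $x\ge0$, we have $r\alpha\ge\frac12\min\{r,d/(64\ell^2)\}\ge d/(2\ell^{16})$. The probability that no step succeeds is therefore at most
\[
\exp(-r\alpha e^{-\lambda-4})\le\exp\Big(-\frac{d\ell^{11}}{2e^4\Delta}\Big)\le\exp\Big(-\frac{d\ell^{10}}{\Delta}\Big).\qedhere
\]
\end{proof}

The lower bound follows by applying these lemmas to both sides of a random bipartite graph.

\begin{thm}\label{lower}
For every sufficiently large integer $\Delta$ and every integer $k$ with $16\log\Delta\le k\le\Delta$, there is a poset $P$ of height two in which each element is greater than at most $k$ elements and less than at most $\Delta$ elements, such that
\[
\dim(P)>\frac{12}{\pi^2}\Big(k-2\sqrt{k\log\Delta}-1\Big)\big(\log\Delta-27\log\log\Delta\big).
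\]
\end{thm}

\begin{proof}
Let $f(x):=x-2\sqrt{x\ell}$. For $x\ge16\ell$, this function is increasing and $f(x)\ge x/2$. Let
\[
t:=\floor*{\tfrac{12}{\pi^2}(f(k)-1)\lambda}.
\]
Take disjoint sets $A_0$ and $B_0$ with $|A_0|=\floor{f(k)/p}$ and $|B_0|=\floor{f(\Delta)/p}$. Let $G$ be the random bipartite graph containing each edge between $A_0$ and $B_0$ independently with probability $p$. Let $Z^*$ consist of the vertices of $A_0$ with degree greater than $\Delta$ and the vertices of $B_0$ with degree greater than $k$.

A \emph{configuration} is a triple $(Z,\cA,\cB)$, where $Z\subseteq A_0\cup B_0$ has size at most $1/(2p)$, $\cA$ is a family of $t$ lists in $A_0\setminus Z$, and $\cB$ is a family of $t$ lists in $B_0\setminus Z$. The set of configurations does not depend on $G$. We claim that each of the following holds with probability $1-o(1)$ as $\Delta\to\infty$, uniformly in $k$.
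\begin{enumerate}
\item[(G1)] $|Z^*|\le1/(2p)$.
\item[(G2)] There is an edge between every $h$-subset of $A_0$ and every $h$-subset of $B_0$.
\item[(G3)] $G$ contains no $K_{3,3}$.
\item[(G4)] For every configuration $(Z,\cA,\cB)$ there are $3$-element sets $X\subseteq A_0\setminus Z$ and $Y\subseteq B_0\setminus Z$ such that, for all $a\in X$ and $b\in Y$, the set $N_G(b)$ blocks $a$ for $\cA$ and the set $N_G(a)$ blocks $b$ for $\cB$.
\end{enumerate}

By Lemma~\ref{chernoff}, each vertex lies in $Z^*$ with probability at most $\Delta^{-2}$. So $\mathbb{E}|Z^*|\le2/(p\Delta)$, and (G1) follows from Markov's inequality. Property (G2) fails with probability at most
\[
\Big(\frac{e\Delta}{ph}\Big)^{2h}e^{-ph^2}\le(\Delta^2e^{-3\ell})^h=\Delta^{-h}.
\]
Property (G3) fails with probability at most $(\Delta/p)^6p^9=\Delta^6p^3=o(1)$.

For (G4), fix a configuration, and let $A:=A_0\setminus Z$ and $B:=B_0\setminus Z$. Then
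\[
k/3\le f(k)-1\le p|A|\le\Delta\qquad\text{and}\qquad\Delta/3\le f(\Delta)-1\le p|B|\le\Delta.
\]
As $f(k)\le f(\Delta)$, Lemma~\ref{twins} applies both to $\cA$ and to $\cB$. Before exposing $G$, fix the resulting sets $X_1,\dots,X_M\subseteq A$, and the corresponding sets $Y_1,\dots,Y_{M'}\subseteq B$. Say that $Y_j$ \emph{dominates} $X_i$ if $N_G(b)$ blocks $X_i$ for at least three vertices $b\in Y_j$. Define domination of $Y_j$ by $X_i$ symmetrically.

Call $j$ \emph{poor} if the set $I$ of indices $i$ for which $Y_j$ does not dominate $X_i$ has size at least $M/4$. In that case, for all but at most $2M$ vertices $b\in Y_j$, the set $N_G(b)$ blocks no $X_i$ with $i\in I$. The sets $N_G(b)\cap A$ are independent $p$-random subsets of $A$. Let $\gamma:=p|A|\ell^{10}/\Delta$. By Lemma~\ref{blocking} and a union bound over $I$ and over a set of $2M$ exceptional vertices,
\[
\mathbb{P}(j\text{ is poor})\le2^Ms^{2M}e^{-\gamma(s-2M)}\le e^{-\gamma s/2}.
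\]
For the last inequality, note that $M\le\Delta p^{-1/3}$ and $\gamma\ge1/\Delta$, so that $2M\le s/4$ and $M\log(2s^2)\le\gamma s/4$.

The sets $Y_j$ are disjoint, so different indices are poor independently. Since $sM'\ge|B|/(8\ell)$, the probability that at least $M'/3$ indices are poor is at most
\begin{equation}\label{failure}
2^{M'}e^{-\gamma sM'/6}\le e^{-\gamma sM'/7}\le\exp\Big(-\frac{p|A||B|\ell^9}{56\Delta}\Big)\le\exp\Big(-\frac{k\ell^9}{504p}\Big).
\end{equation}
If fewer than $M'/3$ indices are poor, then $Y_j$ dominates $X_i$ for more than $\frac23\cdot\frac34MM'=\frac12MM'$ pairs $(i,j)$.

The same argument applies with $A$ and $B$ interchanged, and gives the same final bound in \eqref{failure}. So, except with probability at most $2\exp(-k\ell^9/(504p))$, each direction of domination holds for more than half of the pairs. Then some $X_i$ and $Y_j$ dominate each other, and they contain the sets $X$ and $Y$ required in (G4).

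It remains to count configurations. Each is described by $2t+1\le3k\ell$ sequences of at most $h$ vertices, and $|A_0|+|B_0|+1\le p^{-2}$. So there are at most
\[
p^{-2h(2t+1)}\le\exp(24k\ell^8/p)
\]
configurations. A union bound completes the proof of the claim.

Fix a graph $G$ satisfying (G1)--(G4), and now let $A:=A_0\setminus Z^*$ and $B:=B_0\setminus Z^*$. Let $P$ be the poset on $A\cup B$ whose strict relations are $a<b$ for the edges $ab$ of $G$ with $a\in A$ and $b\in B$. This poset satisfies the degree conditions. Suppose that it is the intersection of linear extensions $L_1,\dots,L_t$, not necessarily distinct. Let $T_j$ list the $\min\{h,|A|\}$ highest elements of $A$ in $L_j$, from the top down. Let $S_j$ list the $\min\{h,|B|\}$ lowest elements of $B$ in $L_j$, from the bottom up. Apply (G4) to the configuration $(Z^*,(T_j),(S_j))$. By (G3), there are non-adjacent vertices $a\in A$ and $b\in B$ such that $N_G(b)$ blocks $a$ and $N_G(a)$ blocks $b$.

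Since $a$ and $b$ are incomparable, $b$ is below $a$ in some $L_j$. If $a\in T_j$, then some neighbour of $b$ precedes $a$ in $T_j$. That neighbour is above $b$ in $L_j$, which is impossible in a linear extension. So $a\notin T_j$, and symmetrically $b\notin S_j$. Hence $|T_j|=|S_j|=h$, all of $S_j$ is below $b$ in $L_j$, and all of $T_j$ is above $a$. Thus there is no edge between $T_j$ and $S_j$, contradicting (G2). Therefore $\dim(P)\ge t+1$.
\end{proof}

The comparability graph of the poset in Theorem~\ref{lower} is bipartite and has maximum degree at most $\Delta$. Taking $k=\Delta$, for large $\Delta$ we obtain
\[
\dim(\Delta)\ge\frac{12}{\pi^2}\,\Delta(\log\Delta-27\log\log\Delta-1),
\]
and by Lemma~\ref{dimbox} the same lower bound holds for $2\bx_{\mathrm{bip}}(\Delta)$. With Theorem~\ref{upper}, this proves \eqref{main}, \eqref{bip} and \eqref{gen}. The two theorems with general $k$ give \eqref{unequal}.

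A graph is \emph{$k$-degenerate} if each of its non-empty subgraphs has minimum degree at most $k$. This holds for the comparability graph in Theorem~\ref{lower}, because all degrees on one side are at most $k$. Lemma~\ref{dimbox} and the $O(k\log\Delta)$ upper bound of Majumder and Mathew~\cite{MM26} therefore give the following.

\begin{cor}\label{degenerate}
For $\Delta\ge2$ and $16\log\Delta\le k\le\Delta$, the largest boxicity of a $k$-degenerate graph with maximum degree at most $\Delta$ is $\Theta(k\log\Delta)$.
\end{cor}

\section{Open Problems}

\begin{itemize}
\item Does $\bx(\Delta)/(\Delta\log\Delta)$ converge, and if so, to which point of $[6/\pi^2,12/\pi^2]$? The saving for bipartite graphs comes from using both ends of an ordering in one coordinate. This requires that no edge join the two ends.

\item What is the order of the error in \eqref{main}? In particular, is it $O(\Delta)$?

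\item How slowly may $k$ grow in \eqref{unequal}? Some growth is needed, since for fixed $k$ the argument with suitable permutations in~\cite{SW20} gives $\dim(k,\Delta)=O(\log\log\Delta)$.
\end{itemize}

\end{document}
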